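\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\HH{\mathbb H}
\newcommand\cX{\mathcal X}
\newcommand\cJ{\mathcal J}
\newcommand\bl{{\bar\lambda}}
\renewcommand{\Re}{\mathop{\mathrm{Re}}}
\renewcommand{\Im}{\mathop{\mathrm{Im}}}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Wave breaking for large data]{Universality of wave breaking for the dispersionless Kadomtsev-Petviashvili equation with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dispersionless Kadomtsev-Petviashvili equation is the basic integrable model of multidimensional wave breaking. Using a formal inverse spectral transform, Manakov and Santini predicted that its localized solutions break in a universal way.

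In this paper we prove this prediction, up to the breaking time, for smooth compactly supported data of arbitrary size. Every solution with finite lifespan $T$ remains bounded, $u_x$ is bounded from above, and $\inf u_x$ is comparable to $-1/(T-t)$. For an open dense set of such data the solution breaks at exactly one point, with a cubic profile.
\end{abstract}
\maketitle

\section{Introduction}

The dispersionless Kadomtsev-Petviashvili equation (dKP)
\beq\label{dKP}
(u_t+uu_x)_x+u_{yy}=0,
\eeq
known in acoustics as the Khokhlov-Zabolotskaya equation, combines nonlinear steepening with diffraction and focusing. It holds exactly when the vector fields
\beq
\hat L_1=\partial_y+\lambda\partial_x-u_x\partial_\lambda,\qquad
\hat L_2=\partial_t+(\lambda^2+u)\partial_x+(u_y-\lambda u_x)\partial_\lambda
\eeq
commute. Manakov and Santini built a formal inverse spectral transform on this pair \cite{MS1}, and deduced from it a universal description of the first singularity \cite{MS2}, \cite{MS3}. Their argument assumes that a nonlinear Riemann-Hilbert problem is solvable, and that the resulting implicit formula for $u$ stays smooth and nondegenerate at the breaking time. It also requires holomorphic eigenfunctions of $\hat L_1$ up to the real $\lambda$ axis. Grinevich and Santini \cite{GS} constructed these eigenfunctions for large $|\Im\lambda|$, by solving a complex forced Hopf equation.

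In this paper we establish the predicted picture without using globally defined eigenfunctions. Let $U=u(\cdot,\cdot,0)\in C_c^\infty(\RR^2)$ be {\bf any} datum whose lifespan $T$ is finite. We prove that
\beq\label{main}
|u|\le C,\qquad u_x\le C,\qquad
-\frac{C}{T-t}\le\inf_{x,y}u_x(x,y,t)\le C-\frac{c}{T-t},
\eeq
and that, near a singularity, $du$ is a finite sum of characteristic covectors plus a bounded term (Theorem~\ref{th1}). If there is one such covector, then $x$ is a smooth function of $(u,y,t)$ up to the time $T$ (Theorem~\ref{th2}). For an open dense set of these data there is exactly one singular point $(x_*,y_*,T)$, and
\beq\label{cusp}
\lim_{t\to T}(T-t)\inf_{x,y}u_x=-1,\qquad u(x,y_*,T)-u_*\sim-c\,(x-x_*)^{1/3}
\eeq
(Theorem~\ref{th3}). We do not study $t>T$, nor the question of which data have $T<\infty$. A wide truncation in $y$ of a plane pulse is an example.

The cubic profile was observed numerically in \cite{GKE}, and is the starting point of \cite{DGK}. The rigorous descriptions of multidimensional shock formation that we know (see \cite{Al}, \cite{Ch}, \cite{BSV}, \cite{KWYY}) concern small or specially prepared data. For large data other singularities may occur, such as the implosions of compressible fluids \cite{MRRS}. The inverse spectral transform was justified in \cite{GSW} for the Pavlov equation, whose small solutions do not break.

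Our main tool is a holomorphic disc attached to each point of space-time. Such discs come from the Einstein-Weyl geometry of dKP \cite{DMT}, in the Lorentzian form due to LeBrun and Mason \cite{LM}; their target is analogous to the transport twistor space of \cite{BP}. A disc is also a solution of the complex Hopf equation of \cite{GS} with a free boundary. Quastel and Rodriguez \cite{QR} recently expressed the weak zero-dispersion limit of KP-II through a variational problem which formally leads to the same equation. What is new here is the uniform control of the discs and of their degenerations.

\section{Real characteristics of the Lax pair}

Let $U$ be supported in $|x|,|y|<R$. By $u$ we mean the maximal smooth solution vanishing for $x\ge R$ (Lemma~\ref{local} of the Appendix). We write $P=(x,y,t)$, $\lambda=a+ib$, $\HH=\{b>0\}$, and $\wedge$ also denotes the determinant of two vectors. Functions of $\lambda$ are not assumed to be holomorphic.

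The forms
$$
\theta_1=dx-\lambda\,dy-(\lambda^2+u)\,dt,\qquad \theta_2=d\lambda+u_x\,dy+(\lambda u_x-u_y)\,dt
$$
annihilate $\hat L_1,\hat L_2,\partial_\bl$. By (\ref{dKP}),
\begin{align*}
d\theta_1&=-\theta_2\wedge(dy+2\lambda\,dt)-u_x\theta_1\wedge dt,\\
d\theta_2&=\theta_1\wedge\big(u_{xx}dy+(\lambda u_{xx}-u_{xy})dt\big)+u_x\theta_2\wedge dt.
\end{align*}
They also annihilate the {\bf real} vector field of the system
\beq\label{ray}
\dot x=u-|\lambda|^2,\qquad \dot y=-2a,\qquad\dot\lambda=u_y+\bl u_x,
\eeq
whose solutions we call {\it rays}. The Lie derivatives of $\theta_1,\theta_2$ along this field are $u_x\theta_1+2ib\theta_2$ and $(u_{xy}+\bl u_{xx})\theta_1-u_x\theta_2$. Denote by $(X,Y,\Lambda)$, $\Lambda=A+iB$, the value at time $0$ of the ray through $(P,\lambda)$. It follows that
\beq\label{M}
\begin{pmatrix}\Theta_1\\ \Theta_2\end{pmatrix}:=
\begin{pmatrix}dX-\Lambda\,dY\\ d\Lambda+U_x(X,Y)\,dY\end{pmatrix}
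=M\begin{pmatrix}\theta_1\\ \theta_2\end{pmatrix},\quad
M=\begin{pmatrix}p&\alpha\\ q&\beta\end{pmatrix},\quad\det M=1.
\eeq
The functions $X,Y,A$ are even in $b$ and $B$ is odd. Since $\dot b=-u_xb$, the function $\phi=B/b$ is smooth and positive, and along rays
\beq\label{phi}
\dot\phi=u_x\phi,\qquad\phi|_{t=0}=1.
\eeq

A {\it trajectory} is a solution $x=\gamma(y)$ of $\gamma''=-U_x(\gamma,y)$. We identify it with $(\gamma(0),\gamma'(0))\in\RR^2$. Let $\Phi(X,Y,A)$ be the trajectory through $(X,Y)$ with slope $A$, and put $J=\Phi_A$, $\cJ=(\Phi_X,\Phi_A)$. Then $\det\cJ=1$, and along a trajectory
\beq\label{jac}
\frac{d\cJ}{dY}=-\cJ\mathcal K,\qquad\mathcal K=\begin{pmatrix}0&1\\-U_{xx}&0\end{pmatrix}.
\eeq
Thus $J\wedge dJ/dY=1$, and the continuous argument $\vartheta_\gamma(Y)$ of $J$ has a positive derivative. The Jacobi fields along $\gamma$ are the functions $e\wedge J(Y)$, $e\in\RR^2$.

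By (\ref{M}), the real rays issuing from the points $(\gamma(Y),Y,\gamma'(Y))$ fill a surface $x=\gamma(y,t)$, on which
\beq\label{null}
\lambda=\gamma_y,\qquad\gamma_t=\gamma_y^2+u,\qquad\gamma_{yy}=-u_x.
\eeq
We denote their $y$ coordinates by $y_\gamma(Y,t)$. This function increases with $Y$.

\section{Reduction to holomorphic discs}

Fix $P$ with $0<t<T$. We call the map $\lambda\mapsto(X,Y,\Lambda)$ the {\it disc} of $P$. Evaluating (\ref{M}) on $\partial_\bl$ and $\partial_\lambda$ gives
\beq\label{disc}
X_\bl=\Lambda Y_\bl,\quad\Lambda_\bl=-U_xY_\bl,\qquad\alpha=-2iBY_\lambda,\quad\beta=2iB_\lambda .
\eeq
From $d\Theta_1=dY\wedge\Theta_2$ and $d\Theta_2=U_{xx}\Theta_1\wedge dY$ we get
\beq\label{Mbar}
M_\bl=Y_\bl\,\mathcal KM .
\eeq
The second column of this equation reads
\beq\label{ell}
\Delta B=U_{xx}B|\nabla Y|^2,\qquad\operatorname{div}(B^2\nabla Y)=0.
\eeq
Therefore, for any smooth $g$,
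\beq\label{sub}
\Delta\big(Bg(Y)\big)=(g''+U_{xx}g)\,B|\nabla Y|^2 .
\eeq
We shall also use
$$
w=\Phi(X,Y,A)+iBJ\in\CC^2,\qquad(\zeta,v)=\cJ M .
$$
By (\ref{jac}), (\ref{disc}) and (\ref{Mbar}),
\beq\label{Q}
(\zeta,v)_\bl=\mathcal Q\,(\zeta,v),\qquad \mathcal Q=i(BY_\bl\cJ_X-B_\bl\cJ_A)\cJ^{-1},\qquad\operatorname{tr}\mathcal Q=0 .
\eeq
Where $Y$ is bounded, the same formulas give
\beq\label{dw}
|v|\asymp|\nabla B|+|B\nabla Y|,\qquad|\mathcal Q|\le C|v|,\qquad|dw-v\,d\lambda|\le C|B||v| .
\eeq
These constants involve $U$ only through $\sup|U_{xx}|$ and $\sup|U_{xxx}|$. On the real axis $w_a=v=\phi J$. Moreover $w$ is injective there, because different slopes at $P$ give different surfaces (\ref{null}).

For large $|\lambda|$ the backward ray quickly enters $x>R$ and stays there. Hence $\Lambda$ and $\xi=X-\Lambda Y$ are holomorphic eigenfunctions of $\hat L_1$ near $\lambda=\infty$, of polynomial growth. For $x\ge R$ they equal $\lambda$ and $x-\lambda y-\lambda^2t$. Comparing Laurent coefficients, we obtain
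\beq\label{asy}
\Lambda=\lambda+\frac u\lambda+O(\lambda^{-2}),\qquad\xi=x-\Lambda y-\Lambda^2t+O(\lambda^{-2}).
\eeq
In particular $Y=-\Im\xi/B=y+2ta+o(1)$, in the $C^1$ sense.

We state the next lemma in a form which applies also to limits of discs. It combines Rad\'o's nodal argument with the Liouville argument of \cite{BCN}.

\begin{lemma}\label{nodal}
Let $B\ge0$ be locally Lipschitz on $\overline\HH$ and vanish on $\RR$. On $\{B>0\}$ let $(X,Y,\Lambda)$ be a smooth solution of (\ref{disc}), (\ref{ell}), with $Y$ bounded on bounded sets, and let (\ref{asy}) hold. Then, for any $Y_0$:
\begin{enumerate}
\item The sets $\{B>0,\ \pm(Y-Y_0)>0\}$ and $\{B>0\}$ are connected.
\item $B(Y-Y_0)$ cannot have alternating signs on three open segments in $\HH$ issuing from a real point, or on four issuing from a point of $\HH$.
\item $\nabla Y\ne0$ on $\{B>0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
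Suppose that $\Omega$ is a bounded component of $\{B>0,Y>Y_0\}$. Test the second equation (\ref{ell}) on $\Omega$ with $\eta^2(Y-Y_0-\varepsilon)_+$, where $\eta=\eta(B/r)$ vanishes for $B\le r$ and equals $1$ for $B\ge2r$. This gives
$$
\iint_{\Omega\cap\{Y>Y_0+\varepsilon\}}\eta^2B^2|\nabla Y|^2\le C\iint_{\Omega\cap\{B<2r\}}|\nabla B|^2\to0,\qquad r\to0 .
$$
So $Y$ is constant on $\Omega$. Then $B$ is harmonic in $\Omega$ and vanishes on $\partial\Omega$, which is absurd. By (\ref{asy}) there is exactly one unbounded component. The other sign is treated in the same way, and (1) follows.

In (2), join the first and the third segment by a path on which the sign is constant. The resulting Jordan curve encloses a component of the opposite sign, which is impossible.

By (\ref{sub}), $f=B(Y-Y_0)$ solves $\Delta f=U_{xx}|\nabla Y|^2f$. At a critical point of $Y$ with value $Y_0$, its leading term is a harmonic polynomial of degree at least $2$ (Lemma~\ref{facts}). This contradicts (2).
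\end{proof}

For the disc of $P$ the last argument works also at real points, where the degree would be at least $3$. Thus $Y$ has no critical points in $\CC$, and $Y_a>0$ on $\RR$. Each level set of $Y$ in $\overline\HH$ is then a single arc from $\RR$ to infinity. By (\ref{disc}),
$$
X_bY_a-X_aY_b=B|\nabla Y|^2,
$$
so $X$ increases along this arc, with speed $|\alpha|$. Hence $(X,Y)$ is {\bf injective} on $\HH$. We may regard $\lambda$ and $\Lambda$ as functions on its image, where $\Lambda_Y+\Lambda\Lambda_X=-U_x$. This is the Hopf equation of \cite{GS}.

The measure $\nu=\Delta B\,da\,db$ on $\HH$ equals $U_{xx}dXdY$, so its total variation is at most $\|U_{xx}\|_{L^1}$. Let
$$
G(\lambda,\lambda')=\frac1{4\pi}\log\Big(1+\frac{4bb'}{|\lambda-\lambda'|^2}\Big)
$$
be the Green function of $\HH$. From (\ref{sub}) and (\ref{asy}) we obtain
\beq\label{green}
B=b-G\nu,\qquad BY=b(y+2ta)-G(Y\nu).
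\eeq
Letting $\lambda\to\infty$ in the first identity gives a nonlinear Kirchhoff formula:
\beq\label{kirch}
u(P)=\frac1\pi\iint U_{xx}\,b\;dXdY .
\eeq

\section{A sketch of the proof}

\begin{enumerate}
\item The bound on $\nu$ does not depend on $P$. Combined with (\ref{sub}), it makes $w$ uniformly Lipschitz and $u$ bounded.
\item As $t\to T$, the discs converge along subsequences. A limit may have branch points, where $v=0$. Conservation of area in the plane of trajectories shows that they are real and simple.
\item Up to a bounded term, $u_x$ is a sum of negative residues at these points. With (\ref{phi}), this gives (\ref{main}).
\item Near a limit, the discs solve a smooth Fredholm problem. If there is one branch point, then $(u,y,t)$ are coordinates on its space of solutions.
\item Perturbations of $U$ supported far ahead of the wave make all other degenerations non-generic.
\end{enumerate}

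\section{Some a priori estimates on the discs}

From now on we allow data in a small $C^\infty$ neighbourhood of $U$, supported in a fixed rectangle $|x|<R'$, $|y|<R$. We take $t$ less than the lifespan and in $[t_0,2T]$, where $0<t_0<T$ is fixed. The constants do not depend on the datum or on $P$.

Put $s=-y/2t$. The Galilean substitution
$$
\lambda\to\lambda-s,\qquad\Lambda\to\Lambda-s,\qquad X\to X-sY-x-s^2t
$$
reduces (\ref{asy}) and (\ref{green}) to the case $x=y=0$. It replaces the datum by
\beq\label{gal}
U(X+sY+x+s^2t,\,Y),
\eeq
and preserves $M$, $\phi$, $u$ and the norms of $\partial_x^kU$. In this section we use this normalization. Let $S$ be the set of $\lambda$ for which $(X,Y)$ lies in the support of the datum.

\begin{prop}\label{est}
There are constants $C,\rho$ such that:
\begin{enumerate}
\item $|u|\le C$ and $\phi\le C$.
\item $t|a|-C\le|Y|\le C(1+|a|)$.
\item For $|\lambda|\ge\rho$ we have $\phi\ge1/4$ and $|\alpha-Y\beta|\ge t|\lambda|$. If in addition $\lambda\in S$, then $|\alpha|\ge1$; if $\lambda$ is real, then $|A-a|\le C$.
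\item $w$ and $v$ are uniformly bounded on every compact subset of $\CC$.
\end{enumerate}
\end{prop}

\begin{proof}
We proceed in five steps. Fix $K>0$ with $K^2\ge\sup|U_{xx}|$.

{\it Step 1.} Considering separately $b\in[b'/2,2b']$ and the other values of $b$, one finds
$$
\sup_{b>0}\frac{G(\lambda,\lambda')}b\le\frac C{b'}\log\Big(1+\frac{8b'^2}{(a-a')^2}\Big).
$$
Hence $N(a)=\sup_{b>0}b^{-1}G|\nu|(a+ib)$ satisfies $\int N\,da\le C$. Every interval of a certain fixed length therefore contains a point where $N\le1/2$. On the vertical line through it, (\ref{green}) gives $|\phi-1|\le1/2$ and $|\phi Y-2ta|\le R/2$. Since $Y$ has no local extrema and $Y-2ta\to0$ at infinity, we obtain (2) by applying the maximum principle between such lines.

In particular, $S$ lies in a strip of bounded width between two of these lines. Outside the strip $B$ is harmonic, so $|\phi-1|\le1/2$. Inside it $Y$ is bounded, and $Be^{KY}$ is subharmonic in $\HH$ by (\ref{sub}). Comparison with $Cb$ gives $\phi\le C$.

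{\it Step 2.} Let $\lambda_0$ lie in a fixed vertical strip, and let $b_0$ be large. We have $2\pi G\le\log(1+2b/|\lambda-\lambda'|)$, and $|\lambda-\lambda'|\ge|r-|\lambda'-\lambda_0||$ on the circle $|\lambda-\lambda_0|=r$. Averaging over $r\in[\varepsilon,2\varepsilon]$, we find a circle on which $G|\nu|\le C_\varepsilon\log b_0$. Fix $\varepsilon$ small. For large $b_0$, (\ref{green}) gives $B\ge b_0/2$ and $K|Y-2ta_0|\le1$ on this circle. The second inequality then holds inside it as well. There $B\cos K(Y-2ta_0)$ is superharmonic, so $B(\lambda_0)\ge b_0/4$.

{\it Step 3.} For a cutoff function $\eta$ on $\CC$, equations (\ref{ell}) imply
\begin{align*}
\iint\eta^2B^2|\nabla Y|^2&\le4\iint B^2Y^2|\nabla\eta|^2,\\
\iint\eta^2|\nabla B|^2&\le2K^2\iint\eta^2B^2|\nabla Y|^2+4\iint B^2|\nabla\eta|^2 .
\end{align*}
Let $\lambda_0\in\overline\HH$ lie in a fixed vertical strip. A logarithmic cutoff gives
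$$
\iint_{|\lambda-\lambda_0|<r}\big(|\alpha|^2+|\beta|^2\big)\le\frac{C(1+b_0)^2}{\log(1/r)} .
$$
Put $V=v$ for bounded $b_0$, and $V=(\alpha-Y\beta,\beta)/b_0$ for large $b_0$. In both cases $|V_\bl|\le C|V|^2$ for $|\lambda-\lambda_0|<1$. In the first case this is (\ref{Q}), (\ref{dw}). In the second it follows from Step 2 and from $(\alpha-Y\beta,\beta)_\bl=U_{xx}Y_\bl\alpha\,(Y,-1)$. Lemma~\ref{facts} now yields $|\alpha|+|\beta|\le C(1+b)$ in the strip.

{\it Step 4.} Let $|\lambda|$ be large. Within unit distance of $\lambda$ the density $|U_{xx}||\alpha|^2/B$ of $|\nu|$ is at most $C|\lambda|$. Splitting $\int d|\nu|/|\lambda-\lambda'|$ at the distance $|\lambda|^{-1/2}$, we see that $\nabla G\nu$ and $\nabla G(Y\nu)$ are $O(|\lambda|^{1/2})$. Hence
$$
\alpha-Y\beta=-2i(BY)_\lambda=-2t\lambda+O(|\lambda|^{1/2}),\qquad\beta=O(|\lambda|^{1/2}).
$$
This proves the bounds on $\alpha-Y\beta$ and $\alpha$ in (3). Now let $\chi$ be smooth, with $\chi(b)=0$ for $b\le\rho$ and $\chi(b)=b$ for $b\ge2\rho$. By (\ref{kirch}),
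$$
\pi u=\iint U_{xx}(b-\chi(b))\,dXdY-\iint U_x\chi'(b)\,b_X\,dXdY .
$$
Since $|b_X|\le1/|\alpha|$, both integrals are bounded.

{\it Step 5.} For real $|a|\ge\rho$ we have $|A_a-1|\le N$ and $|\xi_a+2ta|\le RN$. At infinity $A-a\to0$ and $\xi+ta^2\to-2tu$. So these two functions are bounded, and $w(\rho)$ is bounded. Step 3 and (\ref{dw}) give (4).
\end{proof}

Apply the Proposition also with $t_0/2$ in place of $t_0$. In the original coordinates, (\ref{ray}) and $\phi\le C$ then give $X\ge x-C+B^2/C$. By (2) and (3), {\bf if $P$ is bounded, then $S$ lies in a fixed disc}. Outside a larger disc the Laurent series (\ref{asy}) are uniformly bounded, by (\ref{green}) and $|u|\le C$.

\section{Limit discs and their branch points}

Consider data $U_n\to U$ and points $P_n\to P_*=(x_*,y_*,T)$, with $t_n$ less than the lifespan of $U_n$. The functions $w_n,B_n,B_nY_n$ are locally uniformly Lipschitz. The $v_n$ are locally uniformly H\"older, by (\ref{Q}). Along a subsequence all of them converge locally uniformly. We call the limit a {\it limit disc}, and we call the discs of Section 3 {\it true} discs.

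On $\{B>0\}$ the functions $Y,X,\Lambda,\alpha,\beta$ converge too. The limit solves the elliptic system (\ref{disc}) there, so it is smooth, and Lemma~\ref{nodal} applies. A point of $\overline\HH$ where $B=0$ will be called a {\it contact point}. At such a point $w$ is real, that is, a trajectory. Contact points may lie in $\HH$.

On a disc of small fixed radius $r$ around any $\lambda_0$, a Neumann series solves $H_\bl=\mathcal Q_nH$ with $H=1+O(r)$. Since $\det H$ is holomorphic, we can arrange that $\det H=1$ and $H(\lambda_0)=1$. If $\lambda_0$ is real, then $H$ is real on $\RR$. The matrices $H$ are equicontinuous in $n$, and
\beq\label{fact}
(\zeta_n,v_n)=H\,(\hat\zeta,\hat v),\qquad\hat\zeta,\hat v\ \mbox{holomorphic},\qquad\hat\zeta\wedge\hat v=1 .
\eeq
Therefore the limit $v$, which does not vanish near infinity, has finitely many zeros, each of finite order. We call them {\it branch points}.

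\begin{lemma}\label{focus}
For a trajectory $\gamma$, let $I_\gamma$ be the set of $Y$ such that $y_\gamma(Y,t)\to y_*$ as $t\to T$.
\begin{enumerate}
\item If $\lambda_n$ tends to a contact point at which $w=\gamma$, then all limit points of $Y_n(\lambda_n)$ belong to $I_\gamma$.
\item The angle $\vartheta_\gamma$ varies by at most $\pi$ on $I_\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Y_n(\lambda_n)\to Y$. On each interval $[0,t]$, $t<T$, the rays through $(P_n,\lambda_n)$ converge to the ray issuing from $(\gamma(Y),Y,\gamma'(Y))$. By Proposition~\ref{est}(2), $|y+2ta|\le C$ along them for $t\ge t_0$. So $|\dot y|\le C$, and $|y_\gamma(Y,t)-y_*|\le C(T-t)$.

(2) The set $I_\gamma$ is an interval. If the claim fails, some Jacobi field has the signs $+,-,+$ at points $Y_1<Y_2<Y_3$ of $I_\gamma$. Then $d=\tilde\gamma-\gamma$ has these signs for all $\tilde\gamma$ in a bounded nonempty open set $\mathcal G$ of trajectories.

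Extend $d$ to $t>0$ by means of the surfaces (\ref{null}). Its zeros in $y$ are simple, by uniqueness for $\gamma_{yy}=-u_x$. At a zero, its derivative along a ray of $\gamma$ is
$$
d_t-2\gamma_yd_y=(\tilde\gamma_y-\gamma_y)^2>0 .
$$
Hence $d$ remains positive on the rays issuing from $Y_1$ and $Y_3$, and the number of its zeros between them is constant. So, at each time $t<T$, every $\tilde\gamma\in\mathcal G$ crosses $\gamma$ between these rays. By Proposition~\ref{est}(3), its slope $a$ at the crossing is bounded.

By (\ref{M}), the area form on the plane of trajectories is $\theta_1\wedge\theta_2$. On $x=\gamma(y,t)$, with $t$ fixed, this form is $(\gamma_y-a)\,dy\wedge da$. Therefore
$$
\operatorname{area}\mathcal G\le C\big(y_\gamma(Y_3,t)-y_\gamma(Y_1,t)\big)\to0,
$$
a contradiction.
\end{proof}

\begin{prop}\label{simple}
All branch points of a limit disc are real and simple.
\end{prop}

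\begin{proof}
Let $\lambda_0\in\overline\HH$ be a zero of $v$ of order $k-1\ge1$. By Lemma~\ref{nodal}(3) it is a contact point. By (\ref{dw}),
$$
w=\gamma+(\lambda-\lambda_0)^k(v_0+o(1)),\qquad v_0\neq0 .
$$
The vector $v_0$ is a complex multiple of a real vector $e$. For real $\lambda_0$ this is clear. For $\lambda_0\in\HH$, $\Im w$ would otherwise wind around $0$ on small circles, whereas $\Im w_n=B_nJ$ has no zeros in $\HH$.

Hence there are segments issuing from $\lambda_0$ along which the direction of $\Im w=BJ$ tends alternately to $e$ and $-e$. There are $k$ of them if $\lambda_0\in\RR$, and $2k$ if $\lambda_0\in\HH$. Since $\vartheta_\gamma$ is strictly increasing, $Y$ has a limit along each segment. By Lemma~\ref{focus} these limits take only two values, one for each direction. Choose $Y_0$ between them. Lemma~\ref{nodal}(2) then gives $\lambda_0\in\RR$ and $k=2$.
\end{proof}

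Let $l\ge0$ be the number of branch points. Near the $j$-th one, rotate $\RR^2$ so that the leading coefficient of $v$ is $(e,0)$, $e>0$. For large $n$ the component $\hat v_1$ in (\ref{fact}) has exactly one zero $\lambda_j$ near this point. It is real, and $\hat v_1'(\lambda_j)\to e$. We claim that
\beq\label{sign}
\hat v_2(\lambda_j)<0 .
\eeq
Indeed, on a short real interval around $\lambda_j$ the vector $\hat v$ turns by approximately $\pi$ if (\ref{sign}) holds, and by approximately $-\pi$ otherwise. The same is true of $v_n=\phi J$. But on this interval $Y_n$ increases, and the trajectory $w_n$ stays close to a fixed one. So the second case is impossible.

\section{From the discs to the gradient catastrophe}

Near infinity $d\Lambda=q\theta_1+\beta\theta_2$. For a tangent vector $D$ at $P$, the function $\theta_2(D)$ is a polynomial in $\lambda$, so (\ref{asy}) gives
\beq\label{du}
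Du=\frac1{2\pi i}\oint\theta_1(D)\,\frac q\beta\,d\lambda .
\eeq

Consider a sequence converging to a limit disc. Enlarge $\rho$ so that $f_0=q/\beta$ is holomorphic and $|\beta|\ge1/2$ for $|\lambda|\ge\rho$. Cover $|\lambda|\le\rho$ by finitely many small discs as in (\ref{fact}), with each branch point the centre of one disc and outside the closures of the others. On each of them put $f_i=\hat\zeta_1/\hat v_1$. We rotate the basis so that $\hat v_1$ stays away from zero, except near the $\lambda_j$. The functions $f_i$ are holomorphic, except for simple poles at the $\lambda_j$, with residues
$$
\kappa_j=\frac1{\hat v_1'(\lambda_j)\,\hat v_2(\lambda_j)}\to-\infty .
$$
Each $f_i$, including $f_0$, has the form $\ell_i(\zeta)/\ell_i(v)$ with a locally bounded covector $\ell_i$. Since $\zeta\wedge v=1$, the differences $f_i-f_k=(\ell_i\wedge\ell_k)/(\ell_i(v)\ell_k(v))$ are uniformly bounded on the overlaps. Patch the $f_i$ by a partition of unity and apply Stokes' formula. For holomorphic $g$ we obtain
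\beq\label{res}
\frac1{2\pi i}\oint_{|\lambda|=2\rho}gf_0\,d\lambda=\sum_{j=1}^l\kappa_jg(\lambda_j)+O\Big(\sup_{|\lambda|\le2\rho}|g|\Big).
\eeq
In particular,
\beq\label{grad}
du=\sum_{j=1}^l\kappa_j\big(dx-\lambda_jdy-(\lambda_j^2+u)dt\big)+O(1).
\eeq

Next let $|x_n|+|y_n|\to\infty$, and use the normalization (\ref{gal}). On a compact set of $\lambda$ the point $(X,Y)$ is bounded. The integral of $|U_{xx}|$, for the datum (\ref{gal}), over a bounded set tends to zero. Hence $|\nu_n|\to0$ locally, and $B_n\to b$ by (\ref{green}). As $|\nabla B_n|\le C|v_n|$, the limit $v$ has no zeros. We repeat the patching with
$$
f_0=\frac{p-Yq}{\alpha-Y\beta}=\frac q\beta+\frac1{\beta(\alpha-Y\beta)},\qquad
(f_0)_\bl=-\frac{Y^2U_{xx}Y_\bl}{(\alpha-Y\beta)^2}.
$$
At infinity $f_0=(u_x-1/2t)\lambda^{-1}+O(\lambda^{-2})$. By Proposition~\ref{est}(3), $|(f_0)_\bl|\,da\,db\le C|\nu|$ for $|\lambda|\ge\rho$, $b>0$. So $u_x(P_n)$ is bounded.

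Put $m(P)=\inf_{\lambda\in\RR}\phi\le1$. Near $\lambda_j$ we have $|v_n|\asymp|\lambda-\lambda_j|+|\kappa_j|^{-1}$, and on bounded real intervals $|v_n|\asymp\phi$. So $1/m\asymp1+\sum|\kappa_j|$ in the first case, and $m\ge c$ in the second. We conclude that, for some $\varepsilon>0$, for all data near $U$ and for $t_0\le t\le T+\varepsilon$ less than the lifespan,
\beq\label{key}
-\frac C{m(P)}\le u_x(P)\le C-\frac c{m(P)} .
\eeq
Indeed, otherwise we could take a sequence violating (\ref{key}) with $C=1/c=n$, with $U_n\to U$ and $\lim t_n\le T$. We have just treated the cases $P_n\to\infty$ and $t_n\to T$. In the remaining case the solutions converge smoothly.

Combining (\ref{key}) with (\ref{phi}) we obtain

\begin{theorem}\label{th1}
Let $U\in C_c^\infty(\RR^2)$ have finite lifespan $T$.
\begin{enumerate}
\item The estimates (\ref{main}) hold on $[0,T)$ with positive constants $c,C$, and $u_x$ is bounded outside a bounded set.
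\item Every sequence $P_n\to(x_*,y_*,T)$, $t_n<T$, has a subsequence along which (\ref{grad}) holds for some $l\ge0$, with $\kappa_j\to-\infty$ and with $\lambda_j$ converging to distinct real numbers.
\item The lifespan is continuous at $U$.
\end{enumerate}
\end{theorem}

\begin{proof}
It remains to prove the rate and (3). Along a real ray $m(P)\le\phi$, so
\beq\label{ode}
\dot\phi\le C\phi-c .
\eeq
As $\phi$ stays positive until the time $T$, it follows that $\phi\ge c(T-t)$. Then (\ref{key}) gives $u_x\ge-C/(T-t)$.

The function $m(t)=\inf_{x,y}m(P)$ is locally Lipschitz on $[0,T)$. Since $\dot\phi\ge-C\phi/m(t)$ along all real rays, $\dot m\ge-C$. Moreover $\liminf_{t\to T}m(t)=0$; otherwise $u_x$ would be bounded, contrary to Lemma~\ref{local}. Hence $m(t)\le C(T-t)$, and (\ref{key}) gives the last inequality in (\ref{main}).

The lifespan is lower semicontinuous by Lemma~\ref{local}. Fix $t_1<T$ close to $T$. Every datum sufficiently near $U$ has a real ray with $\phi(t_1)\le C(T-t_1)$. By (\ref{ode}), its lifespan is at most $t_1+C(T-t_1)$.
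\end{proof}

\section{The linearized problem and the hodograph}\label{sec8}

Fix a limit disc. We first write a smooth boundary value problem satisfied by all nearby discs.

{\it Step 1.} On the bounded set corresponding to $|\lambda|\le3\rho$, replace $w$ by the Borel sum
$$
w=\Phi+iBJ+\sum_{k\ge2}\chi(B/\varepsilon_k)\frac{(iB)^k}{k!}\partial_A^k\Phi ,
$$
where $\chi$ is a cutoff equal to $1$ near $0$. This does not change the boundary values. As a function of $(X,Y,\Lambda)$, the new $w$ is annihilated by $\partial_{\bar\Lambda}$ and $\partial_Y+\Lambda\partial_X-U_x\partial_\Lambda$ to infinite order at $B=0$. For small $\varepsilon_k$ the map $(\Re w,\arg\Im w,|\Im w|)$ is $C^1$ close to $(\Phi,\vartheta,B|J|)$. So it is a local diffeomorphism up to $B=0$.

Equations (\ref{disc}) say that the disc is holomorphic for the complex structure on $\{B>0\}$ with $(1,0)$-forms $\Theta_1,\Theta_2$. Each local inverse of $w$ turns them into $w_b=\mathcal I(w)w_a$, where $\mathcal I^2=-1$. The derivatives of the inverse grow at most like powers of $1/B$. Hence $\mathcal I-i$ vanishes to infinite order as $\Im w\to0$.

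{\it Step 2.} Consider a contact point with value $\gamma$. By Lemma~\ref{focus}, near this point all nearby discs have $Y$ in a fixed interval on which $\vartheta_\gamma$ varies by less than $3\pi/2$. So they all use {\bf one} inverse, defined in a wedge with edge $\RR^2$. Cutting off $\mathcal I-i$ in the variable $\arg\Im w$, we extend $\mathcal I$ smoothly to a neighbourhood of $\gamma$ in $\CC^2$. We then patch the local structures by a partition of unity in $\lambda$. Both operations are performed on Beltrami coefficients, so that $\mathcal I^2=-1$.

{\it Step 3.} Take $\rho$ large. In the definition of $\Phi$, multiply the datum by a cutoff in $\lambda$ which equals $1$ for $|\lambda|\le\rho$ and $0$ for $|\lambda|\ge2\rho$. Then $w=(\xi,\Lambda)$ for $|\lambda|\ge2\rho$. Near the real axis nothing changes, because by (\ref{asy}) the lines $x=\xi+\Lambda y$, for real $|a|\ge\rho$, miss the support. Elsewhere the equation acquires a smooth inhomogeneous term.

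We arrive at the problem
\beq\label{bvp}
\begin{gathered}
w_b=\mathcal I(\lambda,w)w_a+\mathcal F(\lambda,w)\ \mbox{ in }\HH,\qquad w(\RR)\subset\RR^2,\\
w_2-\lambda\to0,\quad w_1+yw_2+tw_2^2-x\to0\quad\mbox{as }\lambda\to\infty,
\end{gathered}
\eeq
which is the Cauchy-Riemann equation for $|\lambda|\ge2\rho$. Its coefficients are smooth. They depend continuously on the datum, and smoothly on its parameters. All nearby true discs and their limits solve (\ref{bvp}). Closeness can be measured by $w$ alone, since $w$ determines a limit disc near infinity, and hence on the connected set $\{B>0\}$. For any solution we define $u$ as the coefficient of $1/\lambda$ in $w_2$.

Compactify $\HH$, and near infinity use as unknowns the two expressions in the second line of (\ref{bvp}). By the standard theory of Cauchy-Riemann operators with totally real boundary conditions (\cite{McS}, Appendices B and C), (\ref{bvp}) is a smooth Fredholm equation from $W^{1,4}$ to $L^4$. Also, its solutions are smooth, and uniformly Lipschitz convergent sequences of solutions converge in $C^\infty$.

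Linearizing (\ref{disc}), we find that $\delta=\cJ(\delta X-\Lambda\delta Y,\ \delta\Lambda+U_x\delta Y)^{T}$ satisfies
\beq\label{lin}
\delta_\bl-\mathcal Q\delta=g,\qquad g=-\delta U_x\,Y_\bl\,J .
\eeq
For a fixed datum, $\delta$ is obtained from $\delta w$ by a pointwise real-linear isomorphism. Near $B=0$ it has the form $1+B\,E(X,Y,\Lambda)$ with smooth $E$, so it is Lipschitz in $\lambda$ by (\ref{dw}). On a limit disc the contact points form a null set, since $d\Im w=\Im(v\,d\lambda)\neq0$ at all but finitely many of them. So (\ref{lin}) describes the linearization there too. We extend $\delta$ to $\CC$ by reflection.

\begin{lemma}\label{index}
Let $\lambda_1,\dots,\lambda_l$ now denote the branch points of the limit disc. For fixed $P$ and a fixed datum, the linearization of (\ref{bvp}) has index $0$. Its kernel is spanned by the vectors $v/(\lambda-\lambda_j)$, and $\delta u=1$ for each of them. The linearized problem with given $\delta P$ and any right-hand side $g$ is solvable if and only if the function
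\beq\label{psi}
\psi=\theta_1(\delta P)+\partial_\bl^{-1}(g\wedge v)
\eeq
vanishes at all $\lambda_j$. In that case $\psi=\delta\wedge v$.
\end{lemma}

\begin{proof}
At a true disc the matrix $(\zeta,v)$ conjugates the linearization to $\partial_\bl$, acting on functions which are real on $\RR$ and vanish at infinity. This operator is invertible, so the index is $0$ at the limit as well.

Since $\operatorname{tr}\mathcal Q=0$, we have $(\delta\wedge v)_\bl=g\wedge v$. At infinity
$$
\delta\wedge v=\delta\xi\,\Lambda_\lambda-\delta\Lambda\,\xi_\lambda=\theta_1(\delta P)+o(1).
$$
This proves $\delta\wedge v=\psi$, and the necessity of the conditions. An element of the kernel is therefore $fv$, where $f$ is meromorphic, vanishes at infinity, and has at most simple poles at the $\lambda_j$. Conversely, every such $f$ with real residues gives an element of the kernel. So the cokernel has dimension $l$, and the $l$ independent necessary conditions are sufficient.
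\end{proof}

This count is of the same kind as the automatic transversality of \cite{HLS}.

\begin{theorem}\label{th2}
Consider a limit disc at $P_*$, and let $u_*$ be its value of $u$.
\begin{enumerate}
\item If $l=0$, then $u$ extends smoothly to $t=T$ near $P_*$.
\item If $l=1$, there is a smooth function $\cX$ near $(u_*,y_*,T)$ such that the hypersurface $x=\cX(u,y,t)$, $t<T$, is a part of the graph of $u$. At $(u_*,y_*,T)$,
$$
\cX=x_*,\qquad\cX_y=\lambda_1,\qquad\cX_u=\cX_{uu}=\cX_{uy}=0,\qquad\cX_{ut}=1,
$$
and the Hessian of $\cX_u$ in $(u,y)$ is negative semidefinite.
\end{enumerate}
\end{theorem}

\begin{proof}
For $l\le1$, variations of $x$ make the linearization surjective. By Lemma~\ref{index}, the nearby solutions of (\ref{bvp}) form a smooth $3$-manifold. Its coordinates are $(x,y,t)$ if $l=0$, and $(u,y,t)$ if $l=1$. The same holds for the data $U_n$, in a fixed coordinate box.

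Consider the part of the box where $t$ is less than the lifespan of $U_n$. The true discs form a nonempty subset of it. This subset is closed, since true discs depend continuously on $P$. It is open, since they form a three-parameter family. So it is the whole part. Letting $n\to\infty$, we see that for $U$ all solutions in the box with $t<T$ are true discs. This proves (1) and the existence of $\cX$.

The condition $\psi(\lambda_1)=0$ gives $\cX_u=0$, $\cX_y=\lambda_1$, $\cX_t=\lambda_1^2+u_*$ at the base point. For $t<T$ we have $\cX_u=1/u_x$, so $\cX_u\le-c(T-t)$ nearby, by Theorem~\ref{th1}. Hence $\cX_u(\cdot,\cdot,T)$ has a local maximum at the base point.

Finally, in hodograph variables (\ref{dKP}) reads
$$
u-\cX_t+\cX_y^2=\cX_u\mathcal Y,\qquad\mathcal Y_u=\cX_{yy}.
$$
On the line $u=u_*$, $y=y_*$ the left side is $O(T-t)$, so $\mathcal Y$ is bounded there. Differentiating in $u$ and letting $t\to T$ along this line, we get $\cX_{ut}=1$.
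\end{proof}

\section{Generic breaking}

Let $\Sigma(U)$ be the set of limit discs with $l\ge1$. By Section 7 and a diagonal argument, it is nonempty, compact, and upper semicontinuous in $U$. We call a disc in $\Sigma(U)$ {\it nondegenerate} if $l=1$ and the Hessian in Theorem~\ref{th2} is negative definite.

\begin{lemma}\label{A4}
At a branch point, $w_{aa}\wedge w_{aaa}=0$.
\end{lemma}

\begin{proof}
Put $\sigma=a-\lambda_j$ and write $w_a=(e\sigma+O(\sigma^2),\,k\sigma^2+O(\sigma^3))$, $e>0$. For true discs, differentiating $w_a=\phi J$ gives
$$
w_a\wedge w_{aa}=\phi^2(Y_a+\phi\,J\wedge J_A)\ge-C|w_a|^3 .
$$
In the limit the left side is $ek\sigma^2+O(\sigma^3)$, so $k\ge0$.

Suppose $k>0$. On an approximating true disc, consider the pairs $a_-<a_+$ near $\lambda_j$ with $w_1(a_-)=w_1(a_+)$. For close pairs $w_2(a_+)-w_2(a_-)$ is negative, by the proof of (\ref{sign}). For pairs at a small fixed distance it is positive. So $w$ has a double point on $\RR$, which is impossible.
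\end{proof}

For the discs in $\Sigma(U)$, our bounds on $P_*$, $S$ and $w$ do not depend on $R'$. Choose $\rho$ large for all of them, and call $\{\lambda\in\HH:|\lambda|>3\rho\}$ the {\it exterior}. Let $\mathcal O$ be a small open disc around $(X_0,0)$, with $X_0$ large. Then $\mathcal O$ lies in the image of the exterior. It is disjoint from all the trajectories given by contact points: these either have bounded $w$, or are the lines of Step 3 above. We now take $R'>X_0+1$ and perturb the datum by $\delta U\in C_c^\infty(\mathcal O)$. In Section~\ref{sec8} we use a correspondingly larger $\rho$. Such perturbations do not affect the definition of $w$ near contact points.

Since $Y_\bl\alpha=-\frac i2B|\nabla Y|^2$, formula (\ref{psi}) becomes, for real $a$,
\beq\label{psi2}
\psi(a)=\theta_1(\delta P)|_{\lambda=a}+\frac1\pi\iint\delta U_x\,\Im\frac1{a-\lambda}\,dXdY .
\eeq
For a true disc and $\delta P=0$ we have in the same way $(\zeta\wedge\delta)_\bl=-\delta U_xY_\bl\,p$, and $\zeta\wedge\delta=\delta u/\lambda+O(\lambda^{-2})$. At fixed $(X,Y)$, (\ref{M}) gives $\lambda_x=-p/\alpha$. Therefore
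\beq\label{var}
\delta u=\frac1\pi\iint\delta U_x\,b_x\,dXdY .
\eeq

\begin{lemma}\label{indep}
Let $F_1,F_2$ be holomorphic for $|\lambda|>3\rho$ and real on $\RR$. If
$$
\iint\delta U_x\,\Im\Big(F_1+\frac{F_2}{\alpha\beta}\Big)dXdY=0\quad\mbox{for all }\delta U\in C_c^\infty(\mathcal O),
$$
then $F_2=0$ and $F_1$ is constant.
\end{lemma}

\begin{proof}
The imaginary part is independent of $X$ in $\mathcal O$. By analyticity it is constant along the level curves of $Y$ in the exterior. For large $|Y|$ these curves reach the real axis, where $\alpha\beta=-ib\phi^2Y_a(1+O(b))$. Hence $F_2=0$. Then $\Im F_1=0$ on these curves.
\end{proof}

\begin{theorem}\label{th3}
Among the data $U\in C_c^\infty(\RR^2)$ with $T<\infty$, those for which $\Sigma(U)$ is a single nondegenerate disc form an open dense set, with respect to $C^\infty$ convergence with supports in a common compact set.

For these data $u$ extends smoothly to $t=T$, except at one point $P_*$. Near $P_*$ it is determined by $x=\cX(u,y,t)$, where $\cX$ is smooth and
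$$
\cX_u=(t-T)-Q(u-u_*,y-y_*)+o\big(|t-T|+|u-u_*|^2+|y-y_*|^2\big)
$$
with a positive definite quadratic form $Q$. In particular (\ref{cusp}) holds.
\end{theorem}

\begin{proof}
The second part follows from Theorems~\ref{th1} and \ref{th2}: for a nondegenerate disc, the hypersurface $x=\cX$ projects bijectively onto a full neighbourhood of $P_*$ in $t\le T$.

To prove the first part we impose three conditions in turn. Each is open, because $\Sigma$ and $l$ are upper semicontinuous, and $T$ and $\cX$ depend continuously on the datum. Each is achieved by arbitrarily small perturbations $U+\sum_{i=1}^Nh_iV_i$, $V_i\in C_c^\infty(\mathcal O)$. The rank conditions below are open. So, by compactness, one finite family $V_i$ and finitely many problems (\ref{bvp}) serve for all of $\Sigma(U)$.

{\it Step 1: all discs in $\Sigma$ have $l=1$.} Near a branch point $\lambda_j$, use the basis of Lemma~\ref{A4}. For nearby solutions of (\ref{bvp}), let $\mu_j$ be the value of $\partial_aw_2$ at the zero of $\partial_aw_1$. A nearby disc branches there exactly when $\mu_j=0$. At a branch point, $d\mu_j$ is a nonzero multiple of $w_{aa}\wedge\delta w_a$. By Lemma~\ref{A4}, $w_{aaa}=kw_{aa}$ there for some $k$. Differentiating $\psi=\delta w\wedge w_a$ twice, we get
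\beq\label{dmu}
2\,w_{aa}\wedge\delta w_a=k\psi'(\lambda_j)-\psi''(\lambda_j).
\eeq
By (\ref{psi2}) and Lemma~\ref{indep}, the $3l$ numbers $\psi(\lambda_j),\psi'(\lambda_j),\psi''(\lambda_j)$ can be prescribed by a choice of $\delta U$. Hence, for suitable $V_i$, the solutions $(w,P,h)$ form a manifold of dimension $N+3$, on which the $d\mu_j$ are independent.

For $i\ne j$ the set $\{\mu_i=\mu_j=0\}$ thus has dimension $N+1$. By Sard's theorem, almost every $h$ is a regular value of its projection to $\RR^N$. The fibre then has one-dimensional tangent spaces. But at a limit disc with these two branch points, (\ref{dmu}) shows that the tangent space contains two independent kernel vectors of Lemma~\ref{index}. So for almost all small $h$ there is no such limit disc.

{\it Step 2: all discs in $\Sigma$ are nondegenerate.} Regard $\lambda$, at fixed $(X,Y)$, as a function of $(u,y,t)$. By (\ref{var}), for $t\le T$,
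\beq\label{varX}
\delta\cX=-\frac1\pi\iint\delta U_x\,\Im\lambda_u\,dXdY .
\eeq
Put $z=\lambda-\cX_y$. By (\ref{grad}) and (\ref{res}), with $g$ a Cauchy kernel, in the exterior
$$
\cX_u\,q/\beta=z^{-1}+\mathcal E,\qquad|\mathcal E|\le C|\cX_u| .
$$
Here $\mathcal E$ is holomorphic in $\lambda$ and smooth in $(u,y,t)$. At $t=T$ it vanishes to second order at the base point, and $\mathcal E_{uu}=0$ there if $\cX_{uuu}=0$. From $p\theta_1+\alpha\theta_2=0$ and $p/\alpha=q/\beta+1/(\alpha\beta)$ we obtain
$$
\lambda_u=-\frac1z-\mathcal E-\frac{\cX_u}{\alpha\beta},\qquad\lambda_y=\frac z{\alpha\beta}+\mathrm{hol},
$$
where hol denotes a holomorphic function of $\lambda$ which is real on $\RR$. Therefore, at the base point,
\begin{gather*}
\lambda_{uu}=-z^{-3},\qquad
\lambda_{uuu}=-3z^{-5}-\cX_{uuy}z^{-2}-\mathcal E_{uu}-\frac{\cX_{uuu}}{\alpha\beta},\\
\lambda_{uuy}=\frac{3z^{-3}-\cX_{uuy}}{\alpha\beta}+\mathrm{hol}.
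\end{gather*}
Suppose that $c_0\delta\cX_u+c_1\delta\cX_{uu}+c_2\delta\cX_{uy}=0$ for all $\delta U$, and apply Lemma~\ref{indep}. From $F_2=0$ we get $c_2=0$ and $c_1\cX_{uuu}=0$. Then $c_1\mathcal E_{uu}=0$, and the constancy of $F_1$ gives $c_1=c_0=0$.

So, for suitable $V_i$, the map $(u,y,t,h)\mapsto(\cX_u,\cX_{uu},\cX_{uy})$ is a submersion. For almost all small $h$, zero is a regular value of its restriction to fixed $h$. At a disc of $\Sigma$, the Jacobian of this restriction is the Hessian determinant of $\cX_u$ in $(u,y)$.

{\it Step 3: $\Sigma$ is a single disc.} Now $\Sigma$ is finite, and its discs lie over distinct points $P_*$. Let $T_i(h)$ be the first time at which $\cX_u$ vanishes near the $i$-th disc. These functions are smooth. The lifespan is $\min_iT_i(h)$, and only the minimizing indices contribute to $\Sigma$. By (\ref{varX}),
$$
\delta T_i=-\frac1\pi\iint\delta U_x\,\Im z^{-3}\,dXdY .
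$$
Suppose that two of these functionals coincide. By analyticity, the corresponding functions $\partial_X\Im z^{-3}$ coincide far out in the common image of the two exteriors. Each of them is smooth inside its image, and is unbounded at the image of the real axis. By (\ref{asy}) the latter is the curve
$$
X=x_*+\frac{(Y-y_*)^2}{4T}+o(1),\qquad|Y|\to\infty .
$$
So the two points $P_*$ coincide, a contradiction. Hence the $T_i(h)$ are distinct for suitable arbitrarily small $h$.
\end{proof}

\section{Appendix. Some auxiliary facts}

\begin{lemma}\label{local}
The equation $u_t+uu_x=\int_x^\infty u_{yy}\,dx'$ with datum $U$ has a unique maximal solution in $\bigcap_kC([0,T);H^k)$ vanishing for $x\ge R$. It is smooth. On each interval $[0,t]$, $t<T$, the solution exists for nearby data and depends continuously on them. If $T<\infty$, then $u_x$ is unbounded.
\end{lemma}

\begin{proof}
The linear flow is the Fourier multiplier $\exp(-itk_y^2/k_x)$. It is unitary on every $H^k$. For $t\ge0$ it is bounded and holomorphic in $\Im k_x>0$, so it preserves the condition $u=0$ for $x\ge R$. The usual energy method then gives existence, uniqueness and continuous dependence, as well as continuation while $\nabla u$ is bounded (compare \cite{QR}, Proposition 1.4). Smoothness in $t$ follows from the equation.

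Suppose that $T<\infty$ and $u_x$ is bounded. Energy estimates bound $u_y$ and all $\partial_x^ku$ in $L^2$. The inequality
\beq\label{aniso}
\|\partial_x^kf\|_\infty\le C\big(\|f\|_2+\|f_y\|_2+\|\partial_x^{2k+2}f\|_2\big)
\eeq
then bounds all $\partial_x^ku$ in $L^\infty$. So the functions $\partial_x^ku_y$ solve a triangular linear system with bounded coefficients, and are bounded in $L^2$. The only new term in the energy estimate for $u_{yy}$ is
$$
\|u_yu_{xy}\|_2\le\|u_y\|_{L^\infty_yL^2_x}\|u_{xy}\|_{L^2_yL^\infty_x}\le C\|u_{yy}\|_2^{1/2}.
$$
Hence $u_{yy}$ is bounded in $L^2$. By (\ref{aniso}), $u_y$ is bounded, and the solution continues past $T$.
\end{proof}

\begin{lemma}\label{facts}
\begin{enumerate}
\item Let $f\not\equiv0$ be a real $C^2$ function in a plane domain, with $|\Delta f|\le C|f|$ locally. Near each zero, $f$ is a nonzero homogeneous harmonic polynomial plus terms of higher order.
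\item Let $V$ be smooth, with $|V_\bl|\le C_0|V|^2$ for $|\lambda-\lambda_0|\le r$. If the $L^2$ norm of $V$ on this disc is small enough in terms of $C_0$, then $|V(\lambda_0)|\le1/r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is the theorem of Hartman and Wintner \cite{HW}. For (2), let $(r-|\lambda-\lambda_0|)|V|$ attain its maximum at $\lambda'$, and suppose that this maximum exceeds $1$. Put $L=|V(\lambda')|$. For $\varepsilon\le1/2$ we have $|V|\le2L$ on the disc $|\lambda-\lambda'|\le\varepsilon/L$. The Cauchy-Pompeiu formula, averaged over the radius, gives $L\le CL(\varepsilon^{-1}\|V\|_2+C_0\varepsilon)$. This is false if we first take $\varepsilon$ small and then $\|V\|_2$ small.
\end{proof}

\end{document}
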